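\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ddb}{\tfrac{i}{2}\partial\bar\partial}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\bf C}}
\newcommand{\T}{{\cal T}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cM}{{\cal M}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf DEGENERATE COMPLEX MONGE-AMP\`ERE EQUATIONS\\[2mm]
ON K\"AHLER MANIFOLDS WITH ARBITRARY BOUNDARY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a second order boundary estimate for the complex Monge-Amp\`ere equation in dimension $m$ which is independent of the infimum of the right hand side $F$, involves no condition on the Levi form, and holds as soon as $F^{1/(m-1)}\in C^{1,1}$. For a possibly degenerate class, and a subsolution which is positive along the boundary, we obtain solutions with bounded Laplacian away from a divisor, up to the boundary. They are $C^{1,1}$ there if $F^{1/m}\in C^{1,1}$, and in particular if $F=0$. A complex version of the theorem of Guan, Trudinger and Wang follows.
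\end{abstract}

\section{Introduction}

We consider two questions about the Dirichlet problem for degenerate complex Monge-Amp\`ere equations. The first is whether regularity up to the boundary depends on the Levi form of the boundary. The second is how the right hand side $F$ may vanish. Both come down to a bound for the double normal derivative which is independent of $\inf F$.

\smallskip
For $F>0$, the problem was solved on strongly pseudoconvex domains by Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS}. B. Guan \cite{G} showed that a subsolution can replace every hypothesis on the boundary, and this was extended to manifolds in \cite{B12,Bo}. For $F\geq0$, the known results restrict the Levi form. Krylov \cite{K} proved $C^{1,1}$ regularity on strongly pseudoconvex domains when $F^{1/m}\in C^{1,1}$; see Dinew-Sroka \cite{DS} for an analytic proof. Following Chen's work on geodesics \cite{C}, Phong and Sturm \cite{PS} treated the homogeneous equation in a degenerate class. They obtained $C^{1,\alpha}$ regularity away from a divisor when the boundary is locally flat, and $C^\alpha$ regularity in general. Flatness was relaxed to weak pseudoconcavity in \cite{Bo}, and Chu-Tosatti-Weinkove \cite{CTW} improved the conclusion to $C^{1,1}$ for such boundaries. For other results under conditions on the Levi form, see P. Guan \cite{Gp} and Yuan \cite{Yu}.

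\smallskip
As for the second question, Guan-Trudinger-Wang \cite{GTW} proved that the real Monge-Amp\`ere equation on a uniformly convex domain has a $C^{1,1}$ solution when $F^{1/(m-1)}\in C^{1,1}$ and the boundary data are $C^{3,1}$. Lyu \cite{L} has recently proved the analogue for the real $2$-Hessian equation. The exponent $1/(m-1)$ is optimal in both the real and the complex case \cite{W,Pl,DPZ}. For the complex equation, Laplacian bounds with this exponent were obtained by B\l ocki \cite{B03} on closed manifolds and by Picard \cite{Pi} for zero boundary values on strongly pseudoconvex domains. We know of no such bound for general boundary values, even on the ball.

\smallskip
We work in the following setting. Let $M$ be the closure of a relatively compact, smoothly bounded domain in a complex manifold of dimension $m\geq2$, with $\pl M\neq\emptyset$. Let $\Omega_0$ be a smooth closed real $(1,1)$-form on a neighborhood of $M$, non-negative on $M$. As in \cite{PS}, assume that there are an effective divisor $E$ on $M$, possibly empty and disjoint from $\pl M$, a metric $H$ on $O(E)$, and $\e>0$, such that
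\begin{equation}\label{E}
\omega\equiv\Omega_0+\e\,\ddb\log H>0\quad\hbox{on }M .
\end{equation}
Let $\sigma$ be the canonical section of $O(E)$, and scale $H$ so that $\|\sigma\|\leq1$. Norms, covariant derivatives and the Laplacian $\Delta$ refer to $\omega$. We say that $h\in C^{1,1}_{loc}(M\setminus E)$ is {\it tame}, with constant $K$, if
\[
|h|+|\na h|+|\na^2h|\leq K\|\sigma\|^{-K}\quad\hbox{a.e.}
\]
Every function in $C^{1,1}(M)$ is tame. Note that $M\setminus E$ contains $\pl M$.

If $\Omega_0>0$ along $\pl M$, we can and shall assume that
\begin{equation}\label{norm}
\|\sigma\|=1\quad\hbox{and}\quad\omega=\Omega_0\quad\hbox{near }\pl M.
\end{equation}
For this, multiply $\log\|\sigma\|^2$ by a cut-off function which vanishes near $\pl M$ and equals $1$ outside a collar where $\Omega_0>0$, and decrease $\e$. Set $\Omega_s=(1-s)\Omega_0+s\omega$.

\begin{theorem}\label{apriori}
{\rm (a priori estimates)} Assume (\ref{E}) and (\ref{norm}), and let $0<s\leq\frac12$. Let $F\in C^\infty(M)$ satisfy $0<F\omega^m<\Omega_s^m$, and let $\Phi\in C^\infty(M)$ solve
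\begin{equation}\label{MAs}
(\Omega_s+\ddb\Phi)^m=F\omega^m,\qquad\Omega_s+\ddb\Phi>0,\qquad\Phi|_{\pl M}=0 .
\end{equation}
Assume that $F^{1/p}$ is tame with constant $K$, where $p=m-1$ or $p=m$. Then there are constants $C,A$, depending only on $M,\Omega_0,E,H,\e$ and $K$, such that

\smallskip
{\rm(i)} $0\leq\Phi\leq C$ and $|\na\Phi|\leq C\|\sigma\|^{-A}$;

{\rm(ii)} $|\na^2\Phi|\leq C$ on $\pl M$;

{\rm(iii)} $|\Delta\Phi|\leq C\|\sigma\|^{-A}$;

{\rm(iv)} $|\na^2\Phi|\leq C\|\sigma\|^{-A}$ if $p=m$.
\end{theorem}

The new estimate is (ii). The other three follow known lines, mainly those of \cite{Y,Ts,B09,PS,GTW,CTW,Chu}. We prove them because the published versions do not quite cover our hypotheses.

\begin{theorem}\label{existence}
Assume (\ref{E}), with no condition on the Levi form of $\pl M$. Let $F\geq0$. Suppose that $\underline\Phi\in C^\infty(M)$ is a subsolution, in the sense that $\underline\Omega=\Omega_0+\ddb\underline\Phi$ is non-negative on $M$, is positive along $\pl M$, and satisfies $\underline\Omega^m\geq F\omega^m$. If $F^{1/(m-1)}$ or $F^{1/m}$ is tame, then the problem
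\begin{equation}\label{MA}
(\Omega_0+\ddb\Phi)^m=F\omega^m,\qquad\Omega_0+\ddb\Phi\geq0,\qquad\Phi|_{\pl M}=\underline\Phi
\end{equation}
has a bounded solution in the sense of Bedford-Taylor, with
\[
|\na\Phi|+|\Delta\Phi|\leq C\|\sigma\|^{-A},\qquad \Phi\in C^{1,\alpha}_{loc}(M\setminus E)\ \hbox{ for all }\alpha<1 .
\]
If $F^{1/m}$ is tame, for instance if $F=0$, then $\Phi$ is tame. In particular $\Phi\in C^{1,1}_{loc}(M\setminus E)$.
\end{theorem}

The case $F=0$ extends \cite[Theorem 2]{PS} and \cite[Theorem 1.1]{CTW} to arbitrary smooth boundaries. Those theorems are stated without positivity along $\pl M$. For general boundaries this hypothesis cannot be dropped, as we show in \S\ref{example}. When $E=\emptyset$, Theorem \ref{existence} applies to every smoothly bounded domain in $\C^m$ with a strictly plurisubharmonic subsolution. On strongly pseudoconvex domains the subsolution always exists, and less smoothness is needed:

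\begin{theorem}\label{domains}
Let $D\Subset\C^m$ be strongly pseudoconvex with $C^{3,1}$ boundary. Let $\varphi\in C^{3,1}(\pl D)$, and let $f\geq0$ with $f^{1/(m-1)}\in C^{1,1}(\bar D)$. Then the plurisubharmonic solution of
\[
\det(U_{i\bar j})=f\ \hbox{ in }D,\qquad U=\varphi\ \hbox{ on }\pl D
\]
has bounded complex Hessian. In particular $U\in C^{1,\alpha}(\bar D)$ for all $\alpha<1$.
\end{theorem}

One point is left open. When only $F^{1/(m-1)}$ is assumed $C^{1,1}$, we bound the full real Hessian on the boundary, but only the complex Hessian in the interior. We do not know whether the solution is then $C^{1,1}$.

\smallskip
The difficulty in (ii) is that the complex tangential Hessian may have small eigenvalues. This happens only in directions where the Levi form is positive. We remove these eigenvalues one at a time by an anisotropic dilation. The idea of rescaling according to the tangential eigenvalues is due to \cite{GTW}. There, convexity provides a supporting hyperplane, and with it lower bounds and gradient bounds for the rescaled solution. Plurisubharmonicity provides neither, and we argue instead on all scales at once. Let $N$ be the best constant in the missing lower bound. A logarithmic gradient estimate bounds the gradient by a power of $N$. The three circles theorem and a barrier then improve the constant $N$ to $o(N)$, so $N$ is bounded.

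\section{Inequalities of B\l ocki, Guan, and Hadamard}

This section collects three known tools in the form we need. For K\"ahler metrics $\omega$ and $g$ with $g^m=F\omega^m$, we write
\[
L=g^{i\bar j}\pl_i\pl_{\bar j},\qquad\T={\rm tr}_g\,\omega\geq mF^{-1/m}.
\]
Norms without a subscript are taken with respect to $\omega$.

\subsection{B\l ocki's inequality}

The following computation is from \cite{B09}.

\begin{lemma}\label{blocki}
Let $g=\nu\omega+\ddb u>0$, with $\nu\in\{0,1\}$. Set $\beta=|\pl u|^2$ and, in normal coordinates for $\omega$, $\cH=\sum_k(|\pl u_k|_g^2+|\pl u_{\bar k}|_g^2)$. Then $|\pl\beta|_g^2\leq2\beta\cH$,
\begin{equation}\label{Lbeta}
L\beta\geq\cH-2\sqrt\beta\,|\pl\log F|-C_\omega\beta\T,
\end{equation}
and, where $\beta>0$,
\begin{equation}\label{Llogbeta}
L\log\beta\geq-C_\omega\T-\frac{2}{\sqrt\beta}\big(|\pl\log F|+|\pl\log\beta|\big)+\frac{2\nu}\beta\,\Re\langle\pl\log\beta,\pl u\rangle_g .
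\end{equation}
Here $C_\omega$ is a bound for the curvature of $\omega$, and $C_\omega=0$ if $\omega$ is flat.
\end{lemma}

\begin{proof}
Inequality (\ref{Lbeta}) follows from $g^{i\bar j}u_{i\bar jk}=(\log F)_k$. Write $\pl\beta=\Psi+\Theta$, with $\Psi=\sum u_{\bar k}\pl u_k$ and $\Theta=\sum u_k\pl u_{\bar k}$. By Cauchy-Schwarz, $|\Psi|_g^2+|\Theta|^2_g\leq\beta\cH$. Hence $|\pl\beta|_g^2\leq2\beta\cH$ and
\[
\beta\cH\geq|\pl\beta-\Theta|_g^2\geq|\pl\beta|_g^2-2\Re\langle\pl\beta,\Theta\rangle_g .
\]
Since $u_{i\bar k}=g_{i\bar k}-\nu\delta_{ik}$, we have $\langle\pl\beta,\Theta\rangle_g=\sum\beta_ku_{\bar k}-\nu\langle\pl\beta,\pl u\rangle_g$. Together with (\ref{Lbeta}), this gives (\ref{Llogbeta}).
\end{proof}

\subsection{Tangential derivatives}

In $\C^m$ write $z=(z',z_m)$, $z_m=x+iy$ and $t=(z',y)\in{\bf R}^{2m-1}$. Given a real function $q(t)$, set
\[
d=x-q(t),\qquad D_\ell=\{|t|\leq\ell,\ 0\leq d\leq\ell\},\qquad\Gamma=\{d=0\}.
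\]
Then $(t,d)$ are coordinates, with coordinate vector fields $T_j=\pl_{t_j}+q_{t_j}\pl_x$ and $\pl_x$. For $K\geq1$, let $\cC(K)$ be the class of triples $(q,\phi,U)$ of real functions, smooth on $D_{1/K}$, which satisfy there:

\smallskip
(A) $q(0)=0$, $\na q(0)=0$, $\|q\|_{C^4}\leq K$, $\|\phi\|_{C^4}\leq K$, and $(\phi_{i\bar j})\geq K^{-1}I$;

(B) $(U_{i\bar j})>0$, $|\na U|\leq K$, $U\geq\phi$, and $U=\phi$ on $\Gamma$;

(C) if $f=\det(U_{i\bar j})$ and $w=f^{1/(2m-2)}$, then $w+\sum_j|T_jw|+\sqrt d\,|w_x|\leq K$.

\smallskip\noindent
The class grows with $K$. Until the end of \S\ref{boundary}, $\omega$ is Euclidean, $g=(U_{i\bar j})$, and positive constants $c,C$ depend only on $m$ and $K$. Since $w\leq K$ and $m\geq2$, we have $\T\geq mw^{-2(m-1)/m}\geq c/w$. Therefore (C) implies
\begin{equation}\label{logf}
\T\geq c,\qquad|T_j\log f|\leq C\T,\qquad|\pl\log f|\leq Cd^{-1/2}\,\T .
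\end{equation}
The next lemma is the barrier argument of \cite{CKNS,G}.

\begin{lemma}\label{tangential}
If $(q,\phi,U)\in\cC(K)$, then $|T_j(U-\phi)|\leq Cd$ on $D_c$ for all $j$.
\end{lemma}

\begin{proof}
Put $u=U-\phi$, so that $0\leq u\leq Cd$. Let $T=\pl_{t_j}+a\pl_x$ be one of the $T_j$, and let $Y=\pl_y+q_y\pl_x$. Differentiating the equation gives
\[
L(Tu)=T\log f-g^{i\bar k}T\phi_{i\bar k}+u_xLa+2\Re(g^{i\bar k}a_iu_{x\bar k}).
\]
From $(1+iq_y)u_x=2u_m+iYu$ we get $(1+iq_y)u_{x\bar k}=2g_{m\bar k}+i(Yu)_{\bar k}+O(1)$. Hence $|L(Tu)|\leq C\T+C\T^{1/2}|\pl Yu|_g$. This holds also for $T=Y$, and so
\[
L\big(\pm Tu+(Yu)^2\big)\geq-C\T .
\]
Let $|t_0|\leq\ell\leq1/(2K)$. On $\{|t-t_0|\leq\ell,\ 0\leq d\leq\ell\}$ set $B=u+\mu(d-d^2/2\ell+|t-t_0|^2)$. For a fixed small $\mu>0$,
\[
LB\leq m-\frac{\T}{2K}-\frac\mu\ell|\pl d|_g^2 .
\]
By the arithmetic-geometric mean inequality, $\T/4K+\mu\ell^{-1}|\pl d|_g^2\geq c(\ell f)^{-1/m}$. We fix $\ell$ so small that this exceeds $m$. Then $LB\leq-\T/4K$. On $\Gamma$ we have $B\geq0$ and $Tu=Yu=0$. On the rest of the boundary $B\geq c$. Thus $\pm Tu\leq CB$ by the maximum principle, and we take $t=t_0$.
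\end{proof}

\subsection{Three circles}

Let $V\leq0$ be plurisubharmonic near $\bar B(z,\varrho_0)$, and let $\cM_z(\varrho)=\max_{\bar B(z,\varrho)}V$. This is a non-positive convex function of $\log\varrho$. Hence
\begin{equation}\label{hadamard}
\cM_z(\varrho)\geq\log_2(\varrho_0/\varrho)\,\cM_z(\varrho_0/2),\qquad0<\varrho\leq\varrho_0/2 .
\end{equation}

\section{The boundary estimate}\label{boundary}

Part (ii) of Theorem \ref{apriori} rests on the following local statement.

\begin{proposition}\label{local}
If $(q,\phi,U)\in\cC(K)$, then $|\na^2U(0)|\leq C(m,K)$.
\end{proposition}

Differentiating $U=\phi$ twice along $\Gamma$ bounds the tangential second derivatives at $0$, and Lemma \ref{tangential} bounds the mixed ones. So it suffices to bound $U_{m\bar m}(0)$. Let $\cA=(U_{\alpha\bar\gamma}(0))_{\alpha,\gamma<m}$, with eigenvalues $0<a_1\leq\dots\leq a_{m-1}$. We prove the following for $k=0,\dots,m-1$ by induction. The case $k=m-1$ is the proposition.

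\medskip\noindent
$(P_k)$\quad{\it For every $K$, the numbers $U_{m\bar m}(0)$ are bounded over all triples in $\cC(K)$ for which $\cA$ has at most $k$ eigenvalues less than $1/K$.}

\medskip
Let $b=(U_{\alpha\bar m}(0))_{\alpha<m}$. Then $U_{m\bar m}(0)=f(0)/\det\cA+b^*\cA^{-1}b$, which proves $(P_0)$. Now assume $(P_{k-1})$, and consider a triple as in $(P_k)$. If $a_k\geq c$, then $(P_{k-1})$ applies with a larger $K$. We may therefore assume that $a_k$ is smaller than any given constant depending on $m$ and $K$.

\subsection{Normalization and rescaling}

Diagonalize $\cA$ by a unitary change of $z'$. Write $z'=(\xi,\eta)$, where $\xi\in\C^k$ corresponds to $a_1,\dots,a_k$. If $k=m-1$, the variable $\eta$ is absent. We have
\[
\cA=(\phi_{\alpha\bar\gamma}(0))-(U-\phi)_x(0)\,(q_{\alpha\bar\gamma}(0)),\qquad0\leq(U-\phi)_x(0)\leq2K .
\]
If $a_k\leq1/(2K)$, it follows that $(q_{\alpha\bar\gamma}(0))\geq1/(4K^2)$ on the $\xi$-space. Make a linear change of $\xi$, and subtract a holomorphic quadratic form in $\xi$ from $z_m$, so that
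\[
q(\xi,0,0)=|\xi|^2+O(|\xi|^3).
\]
These changes have bounded coefficients and bounded inverses. They transform $t$ into a function of $t$, and leave $d$ and $U_{m\bar m}(0)$ unchanged. So (A), (B), (C) persist, with a larger constant. The matrix $\cA$ is now block diagonal, with blocks $\cA'$ and $\cA''\geq K^{-1}I$. Let $r^2$ be the largest eigenvalue of $\cA'$. It is comparable to $a_k$.

Subtract the same affine function from $U$ and $\phi$, so that $U(0)=0$ and $\na U(0)=0$. Let $\psi(t)$ be the restriction of $U$ to $\Gamma$, viewed as a function on $\C^m$ independent of $x$. Then $\|\psi\|_{C^4}\leq C$ and $(\psi_{\alpha\bar\gamma}(0))=\cA$.

Give weight $1$ to $\xi$, and weight $2$ to $\eta$ and $z_m$. The Taylor expansion of $\psi$ has no terms $\Re(c\,\xi_\alpha\bar\eta_\gamma)$, because $\cA$ is block diagonal. If $\lambda(\xi)$ is complex linear, then on $\Gamma$
\[
\Re(-iz_m\lambda)=y\,\Re\lambda+|\xi|^2\,\Im\lambda+(\hbox{terms of weight}\geq4).
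\]
Hence, after subtracting from $U$ and $\phi$ the real part of a holomorphic polynomial with bounded coefficients and no terms of degree less than $2$, we have
\begin{equation}\label{taylor}
\psi=\cA'(\xi,\bar\xi)+\Re P(\xi)+\psi',\qquad P(\xi)=\sum c_{\alpha\gamma\delta}\,\xi_\alpha\xi_\gamma\bar\xi_\delta,
\end{equation}
where all Taylor terms of $\psi'$ have weight at least $4$.

\smallskip
Let $\delta_R(\xi,\eta,z_m)=(R\xi,R^2\eta,R^2z_m)$. For $0<R\leq R_0$, with $R_0=R_0(m,K)$ small, set
\[
U_R=R^{-4}U\circ\delta_R,\qquad\psi_R=R^{-4}\psi\circ\delta_R,\qquad q_R=R^{-2}q\circ\delta_R,\qquad v_R=U_R-\psi_R .
\]
We assume $r\leq R_0$. When working with $U_R$, the symbols $d,T_j,\Gamma,L,\T$ refer to $q_R$ and $U_R$, and we write $D^R_\ell$ for the corresponding regions. All these functions are defined on $D_{40}^R$, and there:

\smallskip
(a) $q_R-|\xi|^2$ is $O(R)$ in $C^4$ and is $O(R|t|^2)$. Its second derivatives in the variables $(\eta,y)$ alone are $O(R^2)$.

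(b) $\psi_R=R^{-2}\cA'(\xi,\bar\xi)+R^{-1}\Re P+\psi_R'$, where $\psi_R'$ is bounded in $C^4$ and is $O(|t|^2)$. The $\eta\bar\eta$ block of the complex Hessian of $\psi_R$ is at least $1/(2K)$.

(c) $|v_R|\leq CR^{-2}d$ and $|\na U_R|\leq CR^{-3}$.

(d) $|T_jv_R|\leq Cd$ if $t_j$ is the real or imaginary part of a component of $\eta$.

\smallskip\noindent
Here (c) is the bound for $\na U$. Property (d) follows from Lemma \ref{tangential}, since $\phi-\psi$ is bounded in $C^2$ and vanishes on $\Gamma$, and since $\eta$ has weight $2$.

We shall show that $U_r$ belongs to a class $\cC(K')$, for a suitable choice of $\phi$.

\subsection{Analytic discs and upper bounds}

The bound for $P$ below corresponds to the one obtained from convexity in the real case \cite{CNS,GTW}.

\begin{lemma}\label{discs}
The coefficients of $P$ are $O(r)$. For $r\leq R\leq R_0$, we have $\|\psi_R\|_{C^4}\leq C$, and there is a point $z_R\in D_1^R$ with $d(z_R)\geq\frac13$ and $U_R(z_R)\geq-C$.
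\end{lemma}

\begin{proof}
Let $e\in\C^k$ be a unit vector, and consider the line $\iota(\tau)=(\tau e,0,2\tau)$. By (a),
\[
d(\iota(\tau))=2\Re\tau-|\tau|^2+O(R|\tau|^2),\qquad|\tau|\leq3 .
\]
For $R_0$ small, the set $\Sigma=\{|\tau|<3:\ d(\iota(\tau))>0\}$ is relatively compact in $\{|\tau|<3\}$ and contains the disc $|\tau-\frac12|<\frac12$. On $\pl\Sigma$ we have
\[
\Re\tau\leq|\tau|^2\leq3\Re\tau,\qquad\tau|\tau|^2=\tau^2+|\tau|^2+O(R|\tau|^2).
\]
The function $W(\tau)=U_R(\iota(\tau))-R^{-1}\Re(P(e)\tau^2)$ is subharmonic on $\Sigma$, and $W(0)=0$, $\na W(0)=0$. Since $P(\tau e)=\tau|\tau|^2P(e)$, property (b) gives
\[
W\leq\kappa|\tau|^2\ \hbox{ on }\pl\Sigma,\qquad\kappa=r^2R^{-2}+R^{-1}\Re P(e)+C .
\]
If $\kappa<0$, then $W\leq\kappa\Re\tau$ on $\pl\Sigma$, hence on $\Sigma$. This contradicts $\na W(0)=0$. So $\kappa\geq0$. Taking $R=r$ and replacing $e$ by $e^{i\vartheta}e$, we find $|P(e)|\leq Cr$. This proves the first two claims.

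Now let $R\geq r$, so that $0\leq\kappa\leq C$. Then $W-3\kappa\Re\tau\leq0$ on $\Sigma$. Let $-\mu$ be its maximum on the circle $|\tau-\frac12|=\frac14$. By the maximum principle,
\[
W-3\kappa\Re\tau\leq\mu\log_2|2\tau-1|\qquad\hbox{for }\tfrac14\leq|\tau-\tfrac12|\leq\tfrac12 .
\]
Differentiating at $0$ along the positive axis gives $2\mu/\log2\leq3\kappa$. Take $z_R=\iota(\tau)$, with $\tau$ a point where the maximum $-\mu$ is attained. There $|t|^2\leq\frac{13}{16}$ and $\frac7{16}\leq2\Re\tau-|\tau|^2\leq\frac{15}{16}$, as required.
\end{proof}

From now on $r\leq R\leq R_0$.

\begin{lemma}\label{upper}
We have $U_R\leq C$ on $D_5^R$ and $v_R\leq Cd$ on $D_4^R$. Moreover $U_R$ satisfies (C), and hence (\ref{logf}), on $D_5^R$, with constants depending only on $m,K$.
\end{lemma}

\begin{proof}
Fix the coordinates $(\eta,z_m)$ of a point of $D_5^R$. By (a), the slice $\{|\xi|<6,\ d>0\}$ is relatively compact in $\{|\xi|<6\}$. Its boundary lies in $\Gamma$, where $U_R=\psi_R\leq C$. So $U_R\leq C$.

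Next, $\Delta v_R\geq-C$, and $v_R=0$ on $\Gamma$. For $|t_0|\leq4$, compare $v_R$ on $\{|t-t_0|\leq1,\ 0\leq d\leq5\}$ with $C_1|t-t_0|^2+C_2(1-e^{-C_3d})$. Choose $C_3$ so that $\Delta(1-e^{-C_3d})\leq-c$, and then $C_2\gg C_1\gg1$. Taking $t=t_0$ gives $v_R\leq Cd$.

Finally, the determinant of the complex Hessian of $U_R$ is $f_R=R^{-2k}f\circ\delta_R$. Thus $w_R=R^{-k/(m-1)}w\circ\delta_R$, and
\begin{equation}\label{wR}
|T_jw_R|+\sqrt d\,|\pl_xw_R|\leq CR^{1-k/(m-1)}\leq C .
\end{equation}
In particular $w_R$ has bounded oscillation. Let $\lambda$ be the infimum of $f_R^{1/m}$ on a ball $B(z_R,c)\subset D_5^R$. Then $U_R-\lambda|z-z_R|^2$ is subharmonic on that ball, so $-C\leq U_R(z_R)\leq C-\lambda c^2$. Hence $\lambda\leq C$, and $w_R\leq C$.
\end{proof}

The exponent $1/(m-1)$ is exactly what is needed in (\ref{wR}) when $k=m-1$.

\subsection{Subsolutions}

On $D_5^R$ set
\[
\phi_N=\psi_R-N\Big(d-\frac{d^2}{20}\Big),
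\]
and note that $\frac34d\leq d-d^2/20\leq d$. For a vector $Z=(Z_\xi,Z_\eta,Z_m)$ of type $(1,0)$, properties (a), (b) and Lemma \ref{discs} give
\begin{align*}
(\psi_R)_{Z\bar Z}&\geq c|Z_\eta|^2-C(|Z_\xi|^2+|Z_m|^2),\\
(q_R)_{Z\bar Z}&\geq\tfrac12|Z_\xi|^2-CR^2(|Z_\eta|^2+|Z_m|^2),\\
|Z_m|^2&\leq C(|Zd|^2+|Z_\xi|^2+R^2|Z_\eta|^2).
\end{align*}
Also $(\phi_N)_{Z\bar Z}=(\psi_R)_{Z\bar Z}+N(1-\frac d{10})(q_R)_{Z\bar Z}+\frac N{10}|Zd|^2$. So, for $R_0$ small, there are constants $N_0\geq3$ and $c_0$ such that
\begin{equation}\label{sub}
(\phi_N)_{Z\bar Z}\geq c\big(N|Z_\xi|^2+|Z_\eta|^2+N|Z_m|^2\big)\qquad\hbox{if }N_0\leq N\leq c_0R^{-2}.
\end{equation}
Let $\T_N\geq\T$ be the trace with respect to $g$ of the form in parentheses. Then $\T_N\geq m(N^{k+1}/f_R)^{1/m}\geq cN^{2/m}$. After increasing $N_0$, we obtain a constant $c_1$ with
\begin{equation}\label{barrier}
L(U_R-\phi_N)\leq-2c_1\T_N,\qquad c_1\T_N\geq10,\qquad\hbox{if }N_0\leq N\leq c_0R^{-2}.
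\end{equation}

From now on, let $N$ be the least number $\geq N_0$ such that
\begin{equation}\label{N}
v_R\geq-\tfrac34Nd\quad\hbox{on }D_5^R,\qquad\hbox{for all }R\in[r,R_0].
\end{equation}
It is finite by (c), and $U_R\geq\phi_N$ on $D_5^R$. Our goal is to bound $N$ independently of $r$.

\subsection{A polynomial gradient bound}

\begin{lemma}\label{gradient}
We have $|\na U_R|\leq CN^8$ on $D_4^R$, for all $R\in[r,R_0]$.
\end{lemma}

\begin{proof}
Let $G\geq2$ be the least number such that $|\pl U_R|^2\leq G$ on $D_4^R$ for all $R\in[r,R_0]$. It is finite by (c). Fix first $R\in[r,R_0]$ with $NR^2\leq c_0$. On $D_1^R$ put
\[
\beta=|\pl U_R|^2,\qquad B=U_R-\phi_N,\qquad B_1=B+\mu(|t|^2+d).
\]
The constant $\mu=\mu(m,K)>0$ is chosen so small that $LB_1\leq-c_1\T_N$. By (\ref{N}) and Lemma \ref{upper}, $0\leq B\leq CNd$. Also $B>0$ in the interior, because $LB<0$. Consider
\[
Q=\log\beta-\sqrt B-\gamma B_1,\qquad\gamma=\mu^{-1}\log G .
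\]
We claim that $Q\leq\log(C_*N^2)$ for a large constant $C_*$. On $\Gamma$ we have $\beta\leq CN^2$, since $-Nd\leq v_R\leq Cd$. On the rest of the boundary $B_1\geq\mu$, so $Q\leq0$.

Suppose that $Q$ has an interior maximum at which $\beta\geq C_*N^2$. There $|\pl B|,|\pl B_1|\leq2\sqrt\beta$. Put $\gamma_1=\gamma+1/(2\sqrt B)$. From $\pl Q=0$ we get $|\pl\log\beta|\leq2\gamma_1\sqrt\beta$. From (\ref{logf}) and $B\leq CNd$ we get
\[
\frac{|\pl\log f_R|}{\sqrt\beta}\leq\frac{C\T}{\sqrt{d\beta}}\leq\frac{C\gamma_1\T}{\sqrt{C_*}} .
\]
Now (\ref{Llogbeta}) with $\nu=0$, and the concavity of the square root, give
\[
0\geq LQ\geq\gamma_1\big(c_1\T_N-4-CC_*^{-1/2}\,\T\big).
\]
By (\ref{barrier}), this is impossible for $C_*$ large. The claim follows.

For $\theta=c/N$, we have $B\leq B_1\leq\min(1,\mu/2)$ on $D^R_\theta$. Hence
\begin{equation}\label{half}
|\pl U_R|^2\leq CN^2G^{1/2}\quad\hbox{on }D_\theta^R .
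\end{equation}
Now let $R'\in[r,R_0]$ be arbitrary, and set $R=4R'/\theta$. Then
\[
U_{R'}=(\theta/4)^{-4}U_R\circ\delta_{\theta/4},\qquad\delta_{\theta/4}(D_4^{R'})\subset D_\theta^R .
\]
If $R\leq R_0$ and $NR^2\leq c_0$, then (\ref{half}) gives $|\pl U_{R'}|^2\leq CN^8G^{1/2}$ on $D_4^{R'}$. Otherwise $R'\geq cN^{-3/2}$, and (c) gives $|\pl U_{R'}|^2\leq CN^9$. Thus $G\leq CN^8G^{1/2}+CN^9$, and so $G\leq CN^{16}$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lower}
We have $N\leq C$.
\end{lemma}

\begin{proof}
Let $0<\theta\leq\frac13$. Constants $C_\theta\geq1$ may depend on $\theta$, while $c,C$ do not.

\smallskip
{\it Step 1: a lower bound for $v_R$.} Let $S=D_3^R\cap\{d\geq\theta\}$. Choose $\varrho_0=c\theta\leq1$ so that the closed balls of radius $\varrho_0$ centered in $S$ lie in the interior of $D_4^R$. Apply (\ref{hadamard}) to $V=U_R-C\leq0$. If $z,\tilde z\in S$ and $|z-\tilde z|\leq\varrho_0/4$, then
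\[
\cM_z(\varrho_0/4)\geq2\cM_z(\varrho_0/2)\geq2\cM_{\tilde z}(\varrho_0/4).
\]
The set $S$ is convex in the coordinates $(t,d)$. So each of its points is joined to $z_R$ by a chain of at most $C_\theta$ such steps. By Lemma \ref{discs}, $\cM_z(\varrho_0/2)\geq-C_\theta$ for all $z\in S$. Using (\ref{hadamard}) again, $\cM_z(\varrho_0N^{-8})\geq-C_\theta\log N$. By Lemma \ref{gradient}, $U_R$ has bounded oscillation on balls of this radius. So $v_R\geq-C_\theta\log N$ on $S$. Where $d\leq\theta$ we use (\ref{N}). Altogether,
\begin{equation}\label{Lambda}
v_R\geq-\Lambda\ \hbox{ on }D_3^R,\qquad\Lambda=\theta N+C_\theta\log N\geq1 .
\end{equation}

{\it Step 2: $v_R\geq-C\Lambda d$ on $D_1^R$.} Let $N'=C_1\Lambda$, where $C_1\geq N_0$ is a large constant independent of $\theta$. If $N'R^2>c_0$, the claim follows from (c). Assume then that $N'R^2\leq c_0$. Fix $t_0=(\xi_0,\eta_0,y_0)$ with $|t_0|\leq1$, and consider
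\[
J=U_R-\phi_{N'}+c_1\big(N'|\xi-\xi_0|^2+|\eta-\eta_0|^2+N'(y-y_0)^2\big)
\]
on the region
\[
\{|\xi-\xi_0|^2+(y-y_0)^2\leq1,\quad|\eta-\eta_0|\leq1,\quad0\leq d\leq\ell\}\subset D_3^R .
\]
By (\ref{barrier}), $LJ<0$. So $J$ attains its minimum on the boundary of the region.

The minimum is not attained on $\{|\eta-\eta_0|=1\}$, provided $\ell=\ell(m,K)$ is small. Indeed, by (d), replacing $\eta$ by $\eta_0$ at fixed $(\xi,y,d)$ lowers $J$ by at least $c_1-C\ell>0$. On $\Gamma$ we have $J\geq0$. On $\{d=\ell\}$ we have $J\geq-\Lambda+\frac34N'\ell$. On the remaining face $J\geq-\Lambda+c_1N'$. Hence $J\geq0$ if $C_1$ is large. At $t=t_0$ this gives $v_R\geq-N'd$ for $d\leq\ell$. For $d\geq\ell$ the claim follows from (\ref{Lambda}).

\smallskip
{\it Step 3.} If $5R\leq R_0$, Step 2 at the scale $5R$ gives $v_R\geq-C\Lambda d$ on $D_5^R$. If $5R>R_0$, the same bound follows from (c). By the minimality of $N$,
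\[
N\leq N_0+C\theta N+CC_\theta\log N .
\]
We choose $\theta$ with $C\theta\leq\frac12$, and conclude that $N$ is bounded.
\end{proof}

We can now finish the induction. Since $N\leq C$, we may assume that $Nr^2\leq c_0$. Consider the triple $(q_r,\phi_N,U_r)$ on $D_1^r$. It satisfies (A) by (a), Lemma \ref{discs} and (\ref{sub}). It satisfies (B) by (\ref{N}) and Lemma \ref{gradient}, and (C) by Lemma \ref{upper}. So it lies in $\cC(K')$ for some $K'=K'(m,K)\geq K$.

Its tangential matrix has blocks $r^{-2}\cA'$ and $\cA''$. The first has $1$ as an eigenvalue, so at most $k-1$ eigenvalues are less than $1/K'$. By $(P_{k-1})$,
\[
U_{m\bar m}(0)=(U_r)_{m\bar m}(0)\leq C .
\]
This proves $(P_k)$, and Proposition \ref{local}.

\section{Proof of Theorem \ref{apriori}}

Constants now have the dependence stated in Theorem \ref{apriori}, and $d$ is the distance to $\pl M$. Let $g=\Omega_s+\ddb\Phi$. At an interior minimum of $\Phi$ we would have $g^m\geq\Omega_s^m>F\omega^m$. So $\Phi>0$ in the interior. Since $\Delta\Phi\geq-C$, comparison with the solution of a linear Dirichlet problem gives $\Phi\leq Cd$. In particular $|\na\Phi|\leq C$ on $\pl M$. Note also that $F\leq C$, and hence $\T\geq c$.

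Following Tsuji \cite{Ts} and Phong-Sturm \cite{PS}, set $u=\Phi-(1-s)\e\log\|\sigma\|^2$. On $M\setminus E$,
\[
g=\omega+\ddb u,\qquad Lu=m-\T,\qquad\|\sigma\|^{-\e}\leq e^u\leq C\|\sigma\|^{-2\e}.
\]
Also $u=\Phi$ near $\pl M$, and $u>0$ in the interior. It suffices to bound each quantity by $Ce^{Au}$. In each test function below, $A$ is taken so large that the function tends to $-\infty$ at $E$. The constant $B\geq1$ will be increased several times, always before $A$ is chosen.

\subsection{The right hand side}

If $h\geq0$ and $h''\leq K_1$ on $[-\ell,\ell]$, then Taylor's formula gives
\begin{equation}\label{sqrt}
|h'(0)|\leq h(0)/\ell+\sqrt{2K_1h(0)} .
\end{equation}
Near a boundary point, use coordinates $(t,d)$ as in \S2.2. The function $(t,\varsigma)\mapsto F^{1/p}(t,\varsigma^2)$ is positive and bounded in $C^2$ on a full neighborhood of the origin. By (\ref{sqrt}) its square root is uniformly Lipschitz. As $p\geq m-1$, it follows that $F^{1/(2m-2)}$ satisfies the bounds in (C).

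Away from the boundary we apply (\ref{sqrt}) with $\ell=c\|\sigma\|$. Altogether, $|\na F^{1/(2m-2)}|\leq Ce^{Bu}d^{-1/2}$ on $M\setminus E$. As in (\ref{logf}), this gives
\begin{equation}\label{F1}
|\pl\log F|\leq Ce^{Bu}(1+u^{-1/2})\,\T .
\end{equation}
Since $\tau\mapsto\tau^{p/(m-1)}$ is convex and increasing, we also have
\begin{equation}\label{F2}
|\na F^{1/(m-1)}|\leq Ce^{Bu},\qquad\na^2F^{1/(m-1)}\geq-Ce^{Bu}.
\end{equation}

\subsection{The gradient and boundary bounds}

Let $\beta=|\pl u|^2$ and $\gamma(u)=Au+\sqrt u$. The function $Q=\log\beta-\gamma(u)$ is bounded above on $\pl M$. At an interior maximum $\pl\log\beta=\gamma'\pl u$, so the last term in (\ref{Llogbeta}) is non-negative. By (\ref{F1}),
\[
0\geq\Big(\gamma'-C-\frac{C\gamma'e^{Bu}}{\sqrt\beta}\Big)\T+|\gamma''|\,|\pl u|_g^2-(m+2)\gamma' .
\]
Take $A\geq4C+2B$. If $\sqrt\beta\leq4Ce^{Bu}$ at this point, then $Q\leq C$. Otherwise $\T\leq2m+4$. Since $F\leq C$, this implies $g\leq C\omega$, and so
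\[
\beta\leq C|\pl u|_g^2\leq C\gamma'/|\gamma''|=C(4Au^{3/2}+2u).
\]
Again $Q\leq C$. This proves (i).

\smallskip
Near a boundary point, let $\phi$ be a local potential for $\omega=\Omega_s$, and put $U=\phi+\Phi$. By (i) and \S4.1, we obtain a triple in $\cC(K')$, with $K'$ uniform over $\pl M$. Proposition \ref{local} gives (ii).

\subsection{The Laplacian bound}

We use the device of \cite{GTW} for the exponent $1/(m-1)$. Let $\lambda$ be the largest eigenvalue of $g$ with respect to $\omega$. By (ii), $\log\lambda-Au$ is bounded above on $\pl M$. Suppose that it has an interior maximum, at which we may assume $\lambda\geq1$. Take normal coordinates for $\omega$ there, in which $g$ is diagonal with entries $\lambda=\lambda_1\geq\dots\geq\lambda_m$. Then $\log(g_{1\bar1}/\omega_{1\bar1})-Au$ has a local maximum too.

Write $g_{i\bar j}=U_{i\bar j}$, $f=\det(U_{i\bar j})$ and $h=f^{1/(m-1)}$. We have
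\[
Lg_{1\bar1}=(\log f)_{1\bar1}+\sum_{i,j}\frac{|U_{i\bar j1}|^2}{\lambda_i\lambda_j}.
\]
The terms with $j=1$ add up to $|\pl g_{1\bar1}|_g^2/\lambda$. Those with $i=j\geq2$ add up to at least $\frac1{m-1}|(\log f)_1-(\log g_{1\bar1})_1|^2$. Moreover $(\log g_{1\bar1})_1=Au_1$, and
\[
(\log f)_{1\bar1}+\frac{|(\log f)_1|^2}{m-1}=(m-1)\frac{h_{1\bar1}}h,\qquad\frac1h\leq(\lambda_2\cdots\lambda_m)^{-1/(m-1)}\leq\T .
\]
By (\ref{F2}) and (i), after increasing $B$,
\[
L\log g_{1\bar1}\geq\frac{(m-1)h_{1\bar1}-2A|h_1||u_1|}{h\lambda}\geq-\frac{CAe^{Bu}}{\lambda}\,\T .
\]
Thus $0\geq(A-C-CAe^{Bu}/\lambda)\T-Am$. Take $A\geq4C+B$. Then either $\lambda\leq4Ce^{Bu}$, or $\T\leq2m$ and $\lambda\leq F\T^{m-1}\leq C$. This proves (iii).

\subsection{The real Hessian bound}

Let $p=m$. The argument is a variant of those in \cite{CTW,Chu}. Increase $B$ so that
\[
(1+\beta)^2+\lambda+|\na F^{1/m}|^2+|\na^2F^{1/m}|\leq Ce^{Bu}.
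\]
Let $W$ be the maximum of $g(V,\bar V)+\Re\na^2u(V,V)$ over unit vectors $V$ of type $(1,0)$. Then $1+W$ is comparable to $1+|\na^2u|$. Put $Z=e^{-Bu}\beta\leq C$, and consider
\[
Q=\log W+Z-Au,\qquad A\geq2B .
\]
It is bounded above on $\pl M$ by (ii). At an interior maximum we may assume that $W\geq C_*A^2e^{2Bu}$, with $C_*$ large, since otherwise $Q\leq C$.

Take normal coordinates in which $W$ is attained at $V=\pl_1$. Let $\phi$ be a local potential for $\omega$, and set $U=\phi+u$ and $f=\det(U_{i\bar j})$. With $\Gamma^k_{ij}$ the Christoffel symbols of $\omega$, put
\[
a=U_{1\bar1},\qquad b=\na_1\na_1u=U_{11}+\chi,\qquad\chi=-\phi_{11}-\Gamma_{11}^ku_k,\qquad\tilde W=a+|b| .
\]
Then $\tilde W/\omega_{1\bar1}\leq W$, with equality at our point. At that point $b$ is real, $W/2\leq b\leq W$, $|\na\chi|\leq C(1+\sqrt\beta)$ and $|L\chi|\leq CW\T$.

Let $X=\pl_1+\pl_{\bar1}$, so that $XXU=2(a+\Re U_{11})$. Write $Xg=\frac1m(X\log f)g+S$, with $S$ trace-free with respect to $g$. Differentiating the equation twice,
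\[
L(XXU)=\frac{m\,XX(f^{1/m})}{f^{1/m}}+|S|_g^2\geq|S|_g^2-Ce^{Bu}\T .
\]
Since $L|b|=L\,\Re b+|\pl\,\Im b|_g^2/b$, we obtain
\[
L\tilde W\geq\tfrac12|S|_g^2+W^{-1}|\pl\,\Im b|_g^2-CW\T .
\]
Next, $i\pl\,\Im b=\pl\tilde W-\Theta$, where
\[
\Theta_j=a_j+\pl_j\bar b=\tfrac1m(X\log f)g_{j\bar1}+S_{j\bar1}+\pl_j\bar\chi .
\]
Set $Y=\pl\log\tilde W$. Then
\begin{align*}
L\log\tilde W&\geq\frac{|S|_g^2}{2W}-\frac2W|\langle Y,\Theta\rangle_g|-C\T,\\
|\langle Y,\Theta\rangle_g|&\leq Ce^{Bu/2}\T|Y|+\sqrt a\,|S|_g|Y|_g+C(1+\sqrt\beta)\T^{1/2}|Y|_g .
\end{align*}
By Young's inequality,
\[
L\log\tilde W\geq-\frac{Ce^{Bu}}W|Y|_g^2-\frac{Ce^{Bu/2}}W|Y|\,\T-C\T .
\]
At the maximum $Y=A\pl u-\pl Z$. Using $|\pl\beta|_g^2\leq2\beta\cH$ and $|\pl\beta|\leq C\sqrt\beta\,W$, we find
\[
|Y|_g^2\leq CA^2e^{Bu}\T+Ce^{-Bu}\cH,\qquad|Y|\leq CAe^{Bu/2}+Ce^{-Bu/2}W .
\]
For $C_*$ large, it follows that $L\log\tilde W\geq-\frac14e^{-Bu}\cH-C\T$, with $C$ independent of $A$. On the other hand, by (\ref{Lbeta}),
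\[
LZ\geq e^{-Bu}\big(L\beta-2B|\pl\beta|_g|\pl u|_g-Bm\beta\big)\geq\tfrac12e^{-Bu}\cH-C\T .
\]
Hence $0\geq\frac14e^{-Bu}\cH+(A-C)\T-Am$. Take $A\geq C$. Since $\cH\geq b^2/\lambda\geq ce^{-Bu}W^2$, we get $W\leq Ce^{Bu}$ at the maximum. So $Q\leq C$, which proves (iv).

\section{Proof of Theorem \ref{existence}}

Replace $\Omega_0$ by $\underline\Omega$, and $H$ by a constant multiple of $He^{-\underline\Phi/\e}$. This reduces us to the case $\underline\Phi=0$. Then arrange (\ref{norm}). These changes multiply $F$ and $\|\sigma\|$ by smooth positive functions, so they preserve the hypotheses.

\subsection{Approximation}

Let $h=F^{1/p}$ be tame, with $p\in\{m-1,m\}$. Let $0\leq\zeta\leq1$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The functions
\[
h_s^0=(1-s)^{m/p}\,\zeta(\|\sigma\|^2/s)\,h,\qquad0<s\leq\tfrac12,
\]
lie in $C^{1,1}(M)$, vanish near $E$, and are tame with a constant independent of $s$. Extend them across $\pl M$, mollify at a sufficiently small scale, and add a small constant. We obtain smooth functions $h_s$, uniformly tame, such that $F_s=h_s^p$ satisfies
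\[
(h_s^0)^p<F_s<(h_s^0)^p+s^m .
\]
Then $F_s\to F$ locally uniformly on $M\setminus E$, and
\[
0<F_s\omega^m<(1-s)^m\Omega_0^m+s^m\omega^m\leq\Omega_s^m .
\]

We use the following existence theorem (\cite[Theorem 1.3]{B12}, \cite[Theorem B]{Bo}). On a compact K\"ahler manifold with smooth non-empty boundary, the Dirichlet problem with smooth positive right hand side has a smooth solution, with positive definite form, whenever it has a smooth subsolution with positive definite form and the given boundary values. Here $0$ is such a subsolution. So (\ref{MAs}), with right hand side $F_s\omega^m$, has a smooth solution $\Phi_s$.

\subsection{Passage to the limit}

Theorem \ref{apriori} applies to $\Phi_s$ with constants independent of $s$. By the $W^{2,q}$ estimates for $\Delta$, which hold up to $\pl M$, a subsequence converges in $C^{1,\alpha}_{loc}(M\setminus E)$ for all $\alpha<1$. The limit $\Phi$ vanishes on $\pl M$ and satisfies (i) and (iii). It also satisfies (iv) when $p=m$.

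Being bounded, $\Phi$ extends across $E$ as an $\Omega_0$-plurisubharmonic function. The Monge-Amp\`ere operator is continuous under locally uniform limits, and for bounded potentials it puts no mass on $E$ \cite{BT76,BT82}. So $\Phi$ solves (\ref{MA}), and Theorem \ref{existence} is proved.

\section{Domains in $\C^m$}

\subsection{Proof of Theorem \ref{domains}}

Choose a strictly plurisubharmonic $C^{3,1}$ defining function $\rho$ near $\bar D$, and a $C^{3,1}$ extension of $\varphi$. Mollify $\rho$, $\varphi$ and $h=f^{1/(m-1)}$ at a scale much smaller than $1/j$, and add $1/j$ to the mollifications of $\rho$ and $h$. Call the results $\rho_j,\varphi_j,h_j$, and let $D^j=\{\rho_j<0\}\Subset D$. Then $\rho_j,\varphi_j$ are bounded in $C^4$, and $h_j>0$ is bounded in $C^2(\bar D^j)$.

For a fixed large $A$, the functions $\phi_j=\varphi_j+A\rho_j$ are uniformly strictly plurisubharmonic, with $\det((\phi_j)_{i\bar k})>h_j^{m-1}$. By \cite{CKNS} there are smooth plurisubharmonic solutions $U_j$ on $\bar D^j$, with determinant $h_j^{m-1}$ and boundary values $\varphi_j$.

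Apply Theorem \ref{apriori} with $E=\emptyset$, $\Omega_0=\omega=\ddb\phi_j$ and $\Phi=U_j-\phi_j$. The proofs of (i), (ii), (iii) use only four derivatives of the boundary and of the potential of $\omega$, and for the upper bound one can take $\Phi\leq-C\rho_j$. So $|\na U_j|+\Delta U_j\leq C$ uniformly in $j$. A subsequence converges to a Lipschitz solution of the Dirichlet problem on $D$, with bounded Laplacian. It equals $U$ by uniqueness \cite{BT76}. The $C^{1,\alpha}$ regularity follows from the $W^{2,q}$ estimates.

\subsection{Positivity along the boundary}\label{example}

We show that Theorem \ref{existence} fails if $\underline\Omega$ is only non-negative along $\pl M$. Let $k\geq2$ be an integer and $\tau=\log|z_2|^2$. Set
\[
M=\{|z_1|^{2k}\leq\tau(1-\tau)\}\subset\C^2,\qquad\phi=|z_1|^{2k+2}+\tau^2,\qquad\Omega_0=\ddb\phi\geq0 .
\]
The boundary is smooth, and (\ref{E}) holds with $E=\emptyset$ and $H=e^{|z|^2-C}$. Let $\Phi$ solve (\ref{MA}) with $F=0$ and $\underline\Phi=0$, and put $U=\phi+\Phi$.

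On $\pl M$ we have $U=(\tau(1-\tau))^{1+1/k}+\tau^2$, so
\[
\tfrac14\tau^{1+1/k}\leq U\leq2\tau^{1+1/k}.
\]
The lower bound extends to $M$ by the comparison principle, because $\tau^{1+1/k}$ is plurisubharmonic. The upper bound extends by the maximum principle on the discs $\{z_2={\rm const}\}$. Letting $\tau\to0$ along $\{z_1=0\}$, we see that $\Phi\notin C^{1,\alpha}(M)$ for any $\alpha>1/k$.

\end{document}
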